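\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem*{cor*}{Corollary}
\newtheorem*{prop*}{Proposition}
\theoremstyle{definition}
\newtheorem*{defn*}{Definition}
\newtheorem*{Remarks}{Remarks}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\m}{\mathbf{m}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\spec}{spec}

\begin{document}

\title{An Almost Everywhere Version of the Analytic Menshov Theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
After one fixed permutation $\sigma$ of the positive integers, every measurable function on the circle is the sum of a series $\sum c_{\sigma(k)}e^{i\sigma(k)t}$ converging almost everywhere. In its natural order the same series converges in measure. The distortion $|\log(\sigma(k)/k)|$ may grow arbitrarily slowly, and the coefficients may be dominated by any monotone sequence outside $\ell^2$. Both conditions are sharp. Convergence everywhere is impossible with positive frequencies. With all frequencies allowed, we construct a nontrivial rearranged series converging to zero at every point, which disproves the Stechkin--Ul'yanov conjecture.
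\end{abstract}
\maketitle

\section{The Analytic Menshov Theorem}

Let $\TT=\RR/2\pi\ZZ$, with normalized Lebesgue measure $\m$, and let $L^0(\TT)$ consist of all measurable $f:\TT\to\CC$. By a classical theorem of Menshov, each such $f$ is the sum of a trigonometric series almost everywhere (a.e.), see \cite{Ba}. Kozma and Olevski\u\i\ \cite{KO1,KO2} discovered that the frequencies $\ZZ^+=\{1,2,\dots\}$ suffice if one asks only for convergence in measure:
\begin{equation}\label{nat}
f(t)=\sum_{k>0}c_ke^{ikt}.
\end{equation}
Their series converges in $L^p$, $p<\infty$, on compacts of almost full measure, and its coefficients may be taken in every $\ell^{2+\eps}$.

Convergence a.e.\ in (\ref{nat}) is in general ruled out by Abel's theorem and the Lusin--Privalov theorem. The latter says that an analytic function in the disc with non-tangential limit zero on a set of positive measure vanishes identically. In \cite{KO3,KO4} the same authors recovered convergence a.e.\ by adding a small series with negative frequencies, and studied how small it can be.

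Here we keep the spectrum positive. We find exactly how much the order of summation has to be distorted to obtain convergence a.e., and exactly which monotone bounds can be imposed on the coefficients.

\section{Menshov Orders}

\begin{defn*}
A permutation $\sigma$ of $\ZZ^+$ is a \emph{Menshov order} if every $f\in L^0(\TT)$ has an expansion
\begin{equation}\label{rea}
f(t)=\sum_{k>0}c_{\sigma(k)}e^{i\sigma(k)t}
\end{equation}
converging a.e.
\end{defn*}

The identity is not a Menshov order. Our main result shows that a very mild change of it is one.

\begin{thm}\label{main}
Let $1\le\omega(k)\to\infty$. There is a permutation $\sigma$ of $\ZZ^+$ with
\begin{equation}\label{dist}
\frac1{\omega(k)}\le\frac{\sigma(k)}k\le\omega(k),\qquad k=1,2,\dots
\end{equation}
and with the following property. For every non-increasing sequence $\rho(k)>0$ with $\sum\rho(k)^2=\infty$, and every $f\in L^0(\TT)$, there are coefficients
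\[
|c_k|\le\rho(k)
\]
and compacts $K_n$, $\m(\TT\setminus K_n)\to0$, such that
\begin{enumerate}
\item[(i)] the expansion \emph{(\ref{nat})} holds in $L^p(K_n)$ for all $n$ and all $p<\infty$, hence in measure;
\item[(ii)] the expansion \emph{(\ref{rea})} holds uniformly on each $K_n$, hence a.e.
\end{enumerate}
\end{thm}

The condition on $\rho$ is necessary for each of (i) and (ii). Indeed, a series with coefficients in $\ell^2$ converges in $L^2$, in any order, to a function of mean zero. The condition on $\omega$ is necessary as well, because Abel's theorem survives a bounded distortion:

\begin{thm}\label{abel}
Let $\sigma$ be a permutation of $\ZZ^+$ with $\sigma(k)/k$ and $k/\sigma(k)$ bounded. Let $\{c_k\}$ be bounded, and let $N_j\uparrow\infty$ be integers with $N_{j+1}/N_j$ bounded. If the partial sums of order $N_j$ of \emph{(\ref{rea})} tend to $f$ a.e., then $F(z)=\sum_{k>0}c_kz^k$ has the non-tangential limit $f(t)$ at $e^{it}$ for almost every $t$.
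\end{thm}

If (\ref{rea}) converges at even one point, then $c_k\to0$. For $f=1$, Theorem \ref{abel} and the Lusin--Privalov theorem would give $F\equiv1$, whereas $F(0)=0$. So we obtain a complete answer.

\begin{cor*}
For non-decreasing $\omega\ge1$ and non-increasing $\rho>0$ the following are equivalent:
\begin{enumerate}
\item[(a)] $\omega$ is unbounded and $\sum\rho(k)^2=\infty$;
\item[(b)] for some $\sigma$ satisfying \emph{(\ref{dist})}, every $f\in L^0(\TT)$ has an a.e.\ convergent expansion \emph{(\ref{rea})} with $|c_k|\le\rho(k)$;
\item[(c)] the same holds for the single function $f=1$.
\end{enumerate}
\end{cor*}

\begin{Remarks}\leavevmode
\begin{enumerate}
\item Part (i) of Theorem \ref{main} involves no rearrangement, and already strengthens Theorems 3 and 4 of \cite{KO1}. The choice $\rho(k)=k^{-1/2}$ gives their $\ell^{2+\eps}$ condition, and one may equally take $(k\log(k+1))^{-1/2}$. Monotonicity cannot simply be omitted, as a majorant supported on the even integers shows. We do not characterize the admissible non-monotone majorants, and we do not treat infinite values of $f$.
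\item For two-sided null series, majorants outside $\ell^2$ go back to Ivashev-Musatov, Arutyunyan and Pogosyan; see \cite{GO} for this subject.
\item Pogosyan \cite{Po} proved that every bounded \emph{complete} orthonormal system has a series whose rearrangements converge a.e.\ to arbitrary measurable functions. For Taylor series which reach every $f$ along a subsequence of partial sums, see \cite{BM,Li}. In these results the rearrangement or subsequence depends on $f$.
\item With $\sigma$ the identity, Theorem \ref{abel} shows that in (\ref{nat}) even the dyadic partial sums cannot in general converge a.e. Gardiner and Manolaki \cite{GM} proved that limits of subsequences of Taylor sums agree a.e.\ with non-tangential limits where both exist. In Theorem \ref{abel} the existence of the latter is the conclusion.
\end{enumerate}
\end{Remarks}

\section{Convergence Everywhere}

One would like to remove the exceptional set in (\ref{rea}), at least for continuous $f$. No permutation achieves this.

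\begin{prop*}
Let $\sigma$ be any permutation of $\ZZ^+$. If \emph{(\ref{rea})} converges to $1$ a.e., then its partial sums are unbounded at every point of a residual set.
\end{prop*}

\begin{proof}
Otherwise, for some $M$, the closed set on which all partial sums are at most $M$ in modulus contains an open arc $I$. Since $c_k\to0$, the series defines a distribution $u$, which does not depend on the order. Bounded convergence against test functions gives $u=1$ on $I$. The Poisson integral of $u$ is $F(z)=\sum c_kz^k$, so $F$ tends to $1$ at the points of $I$. Hence $F\equiv1$, contrary to $F(0)=0$.
\end{proof}

This argument depends on the spectrum being positive. The Stechkin--Ul'yanov conjecture asserts that Cantor's uniqueness theorem holds for every rearrangement of the full trigonometric system. See \cite{SU}, and \cite{Pl} for positive results on special classes of permutations. We show that the conjecture is false.

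\begin{thm}\label{SU}
There are real numbers $a_k,b_k\to0$ and a permutation $\tau$ of $\ZZ^+$ such that
\[
\sum_{k>0}\bigl(a_{\tau(k)}\cos\tau(k)t+b_{\tau(k)}\sin\tau(k)t\bigr)=1\qquad\text{for every }t\in\TT.
\]
\end{thm}

The closest earlier result is again due to Kozma and Olevski\u\i\ \cite{KO5}. They constructed a nontrivial series, with coefficients tending to zero, for which a \emph{subsequence} of the partial sums tends to zero everywhere. Our proof builds on their construction.

Theorem \ref{main} is proved in Sections \ref{s:perm} and \ref{s:rep}, Theorem \ref{abel} in Section \ref{s:abel}, and Theorem \ref{SU} in Section \ref{s:SU}.

\section{The Permutation}\label{s:perm}

We write $e_k(t)=e^{ikt}$, $h_{[r]}(t)=h(rt)$ and $\|h\|_A=\sum|\widehat h(k)|$. The letter $C$ denotes absolute constants. Put
\[
h^{**}=\sup_{a\le b}\Bigl|\sum_{a\le k\le b}\widehat h(k)e_k\Bigr|.
\]
We use two known results.
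\begin{itemize}
\item The Carleson--Hunt inequality \cite{Hu}: $\|h^{**}\|_2\le C\|h\|_2$.
\item Menshov's lemma, in the form \cite[Lemma 2.1]{KO2}: for $\eps,\delta\in(0,1)$ there is a trigonometric polynomial $Q$ with
\begin{equation}\label{men}
\|\widehat Q\|_\infty<\delta,\qquad \m\{|Q-1|>\delta\}<\eps,\qquad\|Q^{**}\|_\infty\le C/\eps.
\end{equation}
\end{itemize}
An \emph{ordered polynomial} $W$ is a trigonometric polynomial with a linear order on its spectrum. We denote by $W^*$ the maximum of the moduli of its partial sums in that order.

As in \cite{KO2}, we work with products $gh_{[r]}$, where $r>2\deg g$. Each frequency of such a product is uniquely of the form $l+rk$ with $|l|\le\deg g$. The natural order is lexicographic with $k$ as the leading index. A rearrangement allows us to make $l$ the leading index instead.

The first lemma follows from \cite[Theorem 7]{KO1}; we include a short direct proof.

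\begin{lem}\label{thick}
If $\Lambda\subset\ZZ^+$ contains arbitrarily long segments, then $1$ is a limit in measure of polynomials with spectrum in $\Lambda$.
\end{lem}

\begin{proof}
Fix $\eta>0$ and put $\psi(z)=(\log^+(|z|/\eta))^{1/2}$. The function $\log|1+e^{i\theta}/2|$ has mean zero and the square root is strictly concave. So the continuous function
\[
\gamma(z)=\psi(z)-\int\psi\bigl(z(1+e^{i\theta}/2)\bigr)\,d\m(\theta)
\]
is positive for $|z|\ge2\eta$. Let $d$ be the infimum of $\int\psi(X)\,d\m$ over all $X=1-R$, where $R$ is a polynomial with spectrum in $\Lambda$.

For any trigonometric polynomial $h$ there are arbitrarily large $\nu$ with $\spec(he_\nu)\subset\Lambda$. Letting $\nu\to\infty$ gives
\[
d\le\iint\psi\bigl(X(t)+h(t)e^{i\theta}\bigr)\,d\m(\theta)\,d\m(t).
\]
By bounded convergence this holds for all bounded measurable $h$. With $h=\frac12X\one_{\{|X|\ge2\eta\}}$ it reads
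\[
\int_{|X|\ge2\eta}\gamma(X)\,d\m\le\int\psi(X)\,d\m-d.
\]
Along a minimizing sequence, therefore, $\m\{2\eta\le|X|\le M\}\to0$ for each $M>2\eta$. Also $\m\{|X|>M\}\le(d+o(1))/\psi(M)$. Hence $\m\{|X|\ge2\eta\}\to0$.
\end{proof}

\begin{lem}\label{pattern}
Let $J\subset(1,2)$ be an open interval, $\Omega=\bigcup_{n\in\ZZ}2^nJ$, and $\eps,\delta\in(0,1)$. There is an ordered polynomial $W\neq0$ with $\spec W\subset\Omega$ and $\|\widehat W\|_\infty\le\delta$, such that the set
\[
G=\{|W-1|\le\delta,\ W^*\le C_0/\eps\}
\]
has measure at least $1-2\eps$. Here $C_0$ is an absolute constant.
\end{lem}

\begin{proof}
By Lemma \ref{thick}, take $R$ with $\spec R\subset\Omega$ and $\m\{|R-1|>\delta/4\}<\eps$. Take $Q$ from (\ref{men}), with $\delta/(4+4\|R\|_A)$ in place of $\delta$. Put $W=QR_{[2^n]}$, where $2^n>2\deg Q$. Then $\|\widehat W\|_\infty\le\delta$. The set $\Omega$ is open and invariant under doubling, so it contains $\spec W$ if $n$ is large.

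Order the frequencies $l+2^nk$ by increasing $l$, and for equal $l$ by increasing $k$. Then
\[
W^*\le Q^{**}|R_{[2^n]}|+\|\widehat Q\|_\infty\|R\|_A .
\]
Thus $G$ contains every point at which both $Q$ and $R_{[2^n]}$ are within $\delta/4$ of $1$.
\end{proof}

We can now define $\sigma$. Let $(\eps_j,\delta_j)$ run over all pairs of rationals in $(0,1)$. Choose disjoint open intervals $J_j\subset(1,2)$. The corresponding sets $\Omega_j$ are then disjoint. Let $W_j,G_j$ be given by Lemma \ref{pattern} for $J_j,\eps_j,\delta_j$, and put $D_j=\deg W_j$.

Choose a power of two $\theta_j\le1/4$ with $\spec W_j+[-\theta_j,\theta_j]\subset\Omega_j$. Define the \emph{cells}
\[
B_{j,s}=\{2^sk+l:\ k\in\spec W_j,\ l\in\ZZ,\ |l|\le\theta_j2^s\}\subset\Omega_j\cap[2^{s-1},2^{s+1}D_j].
\]
We use only $s\in\mathcal S_j=\{s_j,s_j+L_j,s_j+2L_j,\dots\}$. Here $2^{L_j}>4D_j$, and $s_j\ge1$ is so large that $\omega(k)\ge4D_j$ for all $k\ge2^{s_j-1}$. These cells are pairwise disjoint, and for fixed $j$ each lies to the right of the previous one.

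Let $\sigma$ map each cell onto itself, listing its elements $2^sk+l$ as follows: $k$ is the leading index and runs in the order of $W_j$, and for equal $k$ the index $l$ increases. Outside the cells let $\sigma$ be the identity. On $B_{j,s}$ the ratio of $\sigma(k)$ to $k$ lies between $1/(4D_j)$ and $4D_j$, so (\ref{dist}) holds.

\section{The Representation}\label{s:rep}

To keep the coefficients under $\rho$, we share a function among many scales. The idea of a random choice followed by the removal of large coefficients is familiar from the theorem of de Leeuw, Kahane and Katznelson \cite{LKK}. A \emph{step function} will mean a function constant on the dyadic arcs of some generation.

\begin{lem}\label{split}
Let $\varphi$ be a step function, $\theta\le1/4$ a power of two, and $\eta\in(0,1)$. Let $\mathcal S\subset\ZZ^+$ and $a_s>0$ satisfy $\sum_{s\in\mathcal S}2^sa_s^2=\infty$. Then, for $s$ in a finite subset of $\mathcal S$, there are disjoint sets $A_s$ and polynomials $v_s,g_s$ of degree at most $\theta2^s$ such that
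\begin{enumerate}
\item[(a)] $A_s$ is a union of dyadic arcs of measure $2^{-s}$, $\m(A_s)\le\eta$, and $\m(\bigcup A_s)\ge1-\eta$;
\item[(b)] $\sum\|v_s-\varphi\one_{A_s}\|_1\le\eta$ and $\sum\|v_s\|_2^2\le\|\varphi\|_2^2$;
\item[(c)] $\|\widehat{g_s}\|_\infty\le a_s$ and $\sum\|g_s-v_s\|_2^2\le\eta$.
\end{enumerate}
\end{lem}

\begin{proof}
After rescaling $a_s$ and $\eta$ we may assume $|\varphi|\le1$. We shall choose a large $\lambda$, a large power of two $K$, and then a small $\kappa\in(0,1)$. Put
\[
n_s=\theta2^s,\qquad \ell_s=K/n_s,\qquad p_s=\kappa\min(1,n_sa_s^2).
\]
We have $\sum p_s=\infty$ and $\sum\ell_s<\infty$. So we can keep finitely many $s$, all with $\ell_s\le p_s$, in such a way that $\lambda\le\sum p_s\le\lambda+1$. We take them so large that $\varphi$ is constant on the dyadic arcs of measure $\ell_s$, which we call the arcs of level $s$.

Mark each arc of level $s$ with probability $p_s$, all choices being independent. Let $U_s$ be the set not covered by the marked arcs of lower levels; it is a union of arcs of level $s$. Let $A_s$ be the union of the marked arcs of level $s$ in $U_s$. Then
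\begin{equation}\label{E1}
\EE\,\m\Bigl(\TT\setminus\bigcup A_s\Bigr)\le e^{-\lambda},\qquad
\EE\sum\m(A_s)^2\le\sum(p_s^2+p_s\ell_s)\le2\kappa(\lambda+1).
\end{equation}

Let $\Phi_s$ be the Fej\'er kernel of degree $n_s$, and put $v_s=\Phi_s*(\varphi\one_{A_s})$. The second inequality in (b) is clear. The mass of $\Phi_s$ outside $|t|\le\sqrt K/n_s$ is at most $C/\sqrt K$. Hence $\|\Phi_s*\one_I-\one_I\|_1\le C\ell_s/\sqrt K$ for an arc $I$ of level $s$. The first sum in (b) is therefore at most $C/\sqrt K$, which is less than $\eta$ for large $K$.

Write $\varphi\one_{A_s}=p_s\varphi\one_{U_s}+y_s$. Conditionally on the lower levels, $\widehat{y_s}(k)$ is a sum of at most $1/\ell_s$ independent centered variables. Their second absolute moments are at most $p_s\ell_s^2$ and their fourth absolute moments at most $p_s\ell_s^4$. Thus
\[
\EE|\widehat{y_s}(k)|^4\le3(p_s\ell_s)^2+p_s\ell_s^3\le4p_s^2\ell_s^2.
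\]
Define $\widehat{g_s}(k)=\widehat{\Phi_s}(k)\widehat{y_s}(k)$ if $|\widehat{y_s}(k)|\le a_s$, and $\widehat{g_s}(k)=0$ otherwise. Then $\|\widehat{g_s}\|_\infty\le a_s$, and
\[
\EE\|g_s-v_s\|_2^2\le2p_s^2+\frac2{a_s^2}\sum_{|k|\le n_s}\EE|\widehat{y_s}(k)|^4
\le2p_s^2+\frac{24K^2p_s^2}{n_sa_s^2}\le26K^2\kappa p_s.
\]
The sum of these expectations is at most $26K^2\kappa(\lambda+1)$. Choose $\lambda$ with $e^{-\lambda}<\eta/3$, and then $\kappa$ with $26K^2\kappa(\lambda+1)<\eta^2/3$. By (\ref{E1}) and Markov's inequality, (a) and (c) hold together with positive probability.
\end{proof}

\begin{lem}\label{block}
Let $\rho$ be as in Theorem \ref{main} and $\varphi$ a step function. Let $\eps\in(0,1)$ be rational, $\gamma>0$, $1\le p<\infty$ and $N\in\ZZ^+$. There are a polynomial $P$, with $\spec P\subset(N,\infty)$ and $|\widehat P(k)|\le\rho(k)$, and a set $E$ with $\m(E)\ge1-4\eps$, such that on $E$:
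\begin{enumerate}
\item[(a)] $|P-\varphi|\le\gamma$;
\item[(b)] every partial sum of $P$ in the order $\sigma$ has modulus at most $C_0|\varphi|/\eps+\gamma$;
\item[(c)] every partial sum of $P$ in the natural order has modulus at most $2|\varphi|+\gamma+h$, where $h$ depends on the partial sum and $\|h\|_p\le\gamma$.
\end{enumerate}
\end{lem}

\begin{proof}
Take $j$ with $\eps_j=\eps$ and with $\delta=\delta_j$ small. Write $W=W_j$ and $M=\|W\|_A$. Put $a_s=\rho(2^{s+1}D_j)$ and $\mathcal S=\{s\in\mathcal S_j:2^{s-1}>N\}$. Since $\rho$ is monotone, Cauchy condensation gives $\sum_{\mathcal S}2^sa_s^2=\infty$. Apply Lemma \ref{split} with $\theta=\theta_j$ and a small $\eta$, and set
\[
P=\sum_sg_sW_{[2^s]}.
\]
The term with index $s$ has its spectrum in $B_{j,s}$. Its coefficients are at most $a_s$ in modulus, and $a_s\le\rho(k)$ on this cell.

In both orders the cells are traversed one after another, with $k$ leading and $l$ increasing. We claim that each partial sum of $P$, in either order, differs from a function of the form
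\begin{equation}\label{mainterm}
\sum_{s<r}\varphi\one_{A_s}W_{[2^s]}+\varphi\one_{A_r}V_{[2^r]}
\end{equation}
by at most
\[
\Delta=\sum_k|\widehat W(k)|\Bigl(\sum_s(g_s-v_s)e_{2^sk}\Bigr)^{**}
+\delta\max_sv_s^{**}+M\sum_s|v_s-\varphi\one_{A_s}|.
\]
Here $V$ is a partial sum of $W$, taken in the order of $W$ in the case of $\sigma$, and in the natural order in the other case.

To see this, first replace $g_s$ by $v_s$. For each fixed $k$, both orders visit the frequencies $2^sk+l$ increasingly, so the change is bounded by the first term of $\Delta$. The resulting sum is $\sum_{s<r}v_sW_{[2^s]}+v_rV_{[2^r]}$, plus $\widehat W(k)e_{2^rk}$ times a partial sum of $v_r$, for one value of $k$. This last part is bounded by the second term. Finally, replacing $v_s$ by $\varphi\one_{A_s}$ costs at most the third term.

The polynomials $(g_s-v_s)e_{2^sk}$ have disjoint spectra, and $\max_s(v_s^{**})^2\le\sum_s(v_s^{**})^2$. So Lemma \ref{split} and the Carleson--Hunt inequality give
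\[
\|\Delta\|_1\le CM\sqrt\eta+C\delta\|\varphi\|_2+M\eta.
\]
Choose first $\delta$, which fixes $M$, and then $\eta$, so that
\[
\delta\|\varphi\|_\infty\le\gamma/2,\qquad\|\Delta\|_1\le\eps\gamma/2,\qquad\eta\le\eps,\qquad M\|\varphi\|_\infty\eta^{1/p}\le\gamma.
\]
Let
\[
E=\{\Delta\le\gamma/2\}\cap\bigcup_s\{t\in A_s:2^st\in G_j\}.
\]
Each $A_s$ consists of full periods of $t\mapsto2^st$. Hence $\m(\TT\setminus E)\le\eps+\eta+2\eps\le4\eps$.

At $t\in E\cap A_s$ the function (\ref{mainterm}) equals $0$, $\varphi(t)V(2^st)$ or $\varphi(t)W(2^st)$, according as $r<s$, $r=s$ or $r>s$. For the full sum $P$ its value is $\varphi(t)W(2^st)$. The definition of $G_j$ now gives (a) and (b). It also gives (c), with $h=M\|\varphi\|_\infty\one_{A_r}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Suppose $P_1,\dots,P_{n-1}$ are defined, and let $f_n=f-\sum_{i<n}P_i$. Choose a step function $\varphi_n$ with $\m\{|f_n-\varphi_n|>4^{-n}\}\le2^{-n}$. Let $P_n$ and $E$ be given by Lemma \ref{block} for $\varphi_n$, $\eps=2^{-n}$, $\gamma=4^{-n}$ and $p=n$. Take $N$ so large that $\spec P_n$ comes after the earlier spectra in both orders. Put $E_n=E\cap\{|f_n-\varphi_n|\le4^{-n}\}$, so that $\m(\TT\setminus E_n)\le5\cdot2^{-n}$.

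The required series is $\sum P_n$. On $E_{n-1}\cap E_n$ we have $|f_n|\le8\cdot4^{-n}$ and $|\varphi_n|\le9\cdot4^{-n}$. On this set the partial sums of $P_n$ in the order $\sigma$ are therefore bounded by $C2^{-n}$. Its natural partial sums have norm at most $20\cdot4^{-n}$ in $L^n(E_{n-1}\cap E_n)$. So (i) and (ii) hold for any compacts $K_n\subset\bigcap_{i\ge n}E_i$, and these can be chosen with $\m(K_n)\to1$.
\end{proof}

\section{Bounded Distortion}\label{s:abel}

\begin{proof}[Proof of Theorem \ref{abel}]
We identify $\TT$ with the unit circle. Passing to a subsequence, we may assume that the bounded ratios $N_{j+1}/N_j$, $j\ge1$, are at least $2$. With $N_0=0$, put
\[
P_j(z)=\sum_{N_j<k\le N_{j+1}}c_{\sigma(k)}z^{\sigma(k)}.
\]
Then $F=\sum P_j$ in the disc. For some $B$ and all $j\ge1$, the exponents of $P_j$ lie in $[N_j/B,BN_j]$.

Fix $\alpha>1$ and let $\Gamma_\zeta=\{z:|z-\zeta|<\alpha(1-|z|)\}$. Let $\eps>0$ be small. By Egorov's theorem, $\sum P_j$ converges to $f$ uniformly on a compact $K\ne\TT$ with $\m(K)>1-\eps$. In particular $b_j=\max_K|P_j|\to0$.

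Let $\mu$ be the equilibrium measure of $K$, and
\[
g(z)=\int\log|z-\xi|\,d\mu(\xi)-\log\operatorname{cap}K.
\]
We use the following standard facts \cite[\S\S3.3, 4.3, 5.5]{Ra}. The function $g$ is non-negative and subharmonic in $\CC$, harmonic off $K$, and zero a.e.\ on $K$. Every algebraic polynomial $q$ satisfies Bernstein's inequality
\begin{equation}\label{BW}
|q(z)|\le e^{g(z)\deg q}\max_K|q|.
\end{equation}
Finally, $\mu$ is the harmonic measure at infinity of the complement of $K$. Comparison with the exterior of the disc thus gives $\mu\ge\m|_K$.

Consequently the derivative $\mu'$ with respect to $\m$ is at least $1$ a.e.\ on $K$, and $\int_K(\mu'-1)\,d\m\le\eps$. So all $\zeta\in\TT$ outside a set of measure at most $\eps+\sqrt\eps$ satisfy
\[
\zeta\in K,\qquad g(\zeta)=0,\qquad \mu'(\zeta)\text{ exists and is at most }1+\sqrt\eps.
\]
Fix such a $\zeta$. Constants $C_\zeta$ below do not depend on $j$ or on the variable point.

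The disc of radius $s$ about $\zeta$ has $\mu$-measure at most $C_\zeta s$. By Jensen's formula, the mean of $g$ over its boundary is at most $C_\zeta s$. Since $g\ge0$, the sub-mean inequality on the disc of radius $|w-\zeta|$ about $w$ yields
\begin{equation}\label{lip}
g(w)\le C_\zeta|w-\zeta|,\qquad w\in\CC.
\end{equation}
By (\ref{BW}), $|P_j|\le C_\zeta b_j$ on the disc of radius $1/N_j$ about $\zeta$. The Schwarz lemma gives
\begin{equation}\label{low}
|P_j(z)-P_j(\zeta)|\le C_\zeta b_jN_j|z-\zeta|\qquad\text{if }N_j|z-\zeta|\le1,\ j\ge1.
\end{equation}

Next, differentiation and Fatou's theorem give
\[
-2r\frac{\partial}{\partial r}g(r\zeta)=\int\frac{1-r^2}{|\xi-r\zeta|^2}\,d\mu(\xi)-1\longrightarrow\mu'(\zeta)-1\qquad(r\uparrow1).
\]
Together with (\ref{lip}), this shows that $g(r\zeta)\le\sqrt\eps(1-r)$ for $r$ near $1$. By Harnack's inequality in the disc, $g(z)\le C_\alpha\sqrt\eps(1-|z|)$ for $z\in\Gamma_\zeta$ near $\zeta$, where $C_\alpha$ depends only on $\alpha$. Assume that $\eps$ was chosen with $C_\alpha\sqrt\eps\le1/(2B^2)$. Factor the lowest power of $z$ out of $P_j$ and apply (\ref{BW}). For these $z$ and all $j\ge1$ we get
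\begin{equation}\label{high}
|P_j(z)|\le b_j|z|^{N_j/B}e^{BN_jg(z)}\le b_j\exp\Bigl(-\frac{N_j|z-\zeta|}{2B\alpha}\Bigr).
\end{equation}

Let $J$ be the last index with $N_J|z-\zeta|\le1$. By (\ref{low}) and (\ref{high}), the difference $|F(z)-\sum_{j\le J}P_j(\zeta)|$ is at most
\[
|P_0(z)-P_0(\zeta)|+C_\zeta\sum_{j=1}^Jb_j2^{j-J}+\sum_{j>J}b_j\exp\Bigl(-\frac{2^{j-J}}{4B\alpha}\Bigr).
\]
As $z\to\zeta$ in $\Gamma_\zeta$ we have $J\to\infty$, and this bound tends to zero because $b_j\to0$. Hence $F(z)\to f(\zeta)$. It remains to let $\eps\to0$, and then $\alpha\to\infty$.
\end{proof}

\section{The Two-Sided Case}\label{s:SU}

In this section we work with real functions in the Wiener algebra $A(\TT)$. We denote by $S_n$ the usual symmetric partial sum, and put $h_\Lambda=\sum_{k\in\Lambda}\widehat h(k)e_k$. Intervals of frequencies consist of integers. An \emph{ordered set} is a finite symmetric set $\Lambda\ni0$ of integers, listed as $0,\pm k_1,\pm k_2,\dots$. Its initial segments, and the corresponding partial sums, contain only whole pairs $\pm k_i$.

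From \cite{KO5} we take the idea of multiplying contracted copies of functions which have a partial sum that is small on their support. The next lemma is a variant of their basic one. What is new is the absolute bound (c), and the order of summation in Lemma \ref{step} which exploits it.

\begin{lem}\label{H}
For every $\delta\in(0,1)$ there are a real $H\in A(\TT)$ and an ordered set $\Gamma$ such that, with $P=H_\Gamma$,
\begin{enumerate}
\item[(a)] $\widehat H(0)=1$ and $|\widehat H(k)|\le\delta$ for $k\ne0$;
\item[(b)] $|P(t)|\le\delta$ whenever $H(t)\ne0$;
\item[(c)] all partial sums of $P$ in the order of $\Gamma$ are bounded on $\TT$ by an absolute constant $C_1$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\beta=\delta/5$. The functions $1,\cos t,\sin t$ are linearly independent on every arc. So there is a smooth real $h$, supported in $\{1-\cos t\le\beta\}$, with $S_1h=1-\cos t$. Fix an integer $a\ge\|h\|_A/\beta$.

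Take a smooth $u$ supported in $(0,1)$, with $0\le u\le1$, total variation $2$ and $\int_0^1u\ge1-\beta$. For $0\le j<a$ and $0\le t<2\pi$ put $u_j(t)=u(at/2\pi-j)$, and let $U=\sum u_j$. The $u_j$ have disjoint supports. Each has variation $2$, and $U$ is a contraction of a function of variation $2$. Hence all $S_nu_j$ and $S_nU$ are bounded by an absolute constant.

Choose $D\ge1$ so that $\tilde u_j=S_Du_j$ and $\tilde h=S_Dh$ satisfy
\[
\sum_j\bigl(\|u_j-\tilde u_j\|_A\|h\|_A+\|u_j\|_A\|h-\tilde h\|_A\bigr)\le\beta.
\]
In particular $\sum\|u_j-\tilde u_j\|_A\le\beta/2$. With $r_j=(3D)^{j+1}$, put
\[
H_0=\sum_ju_jh_{[r_j]},\qquad\tilde H=\sum_j\tilde u_j\tilde h_{[r_j]},\qquad\text{so that }\|H_0-\tilde H\|_A\le\beta.
\]
The segments $[-D,D]$ and $kr_j+[-D,D]$, where $0<|k|\le D$ and $0\le j<a$, are disjoint. On the first, $\tilde H-1$ has the coefficients of $U-1$, which are at most $\beta$ in modulus. On the others its coefficients are at most $\|h\|_A/a\le\beta$. So all coefficients of $H_0-1$ are at most $2\beta$.

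Let $\Gamma$ be the union of $[-D,D]$ and the segments $\pm r_j+[-D,D]$. Then $\tilde H_\Gamma=\sum\tilde u_j(1-\cos r_jt)$. Thus $(H_0)_\Gamma$ is within $2\beta$ of $\sum u_j(1-\cos r_jt)$. If $H_0(t)\ne0$, exactly one $u_j(t)$ is nonzero, and for this $j$ we have $1-\cos r_jt\le\beta$. Hence $|(H_0)_\Gamma(t)|\le3\beta$.

Order $\Gamma$ by listing first $[-D,D]$ according to modulus. Then, for $j=0,\dots,a-1$ in turn, list the pairs $\pm(r_j+l)$ with $l=0,1,-1,\dots,D,-D$. A partial sum of $\tilde H_\Gamma$ is either some $S_nU$, or differs by at most $1$ from
\[
S_DU-\sum_{i<j}\tilde u_i\cos r_it-(S_nu_j)\cos r_jt
\]
for some $j$ and $n$. These functions are bounded by an absolute constant, since $\sum|\tilde u_i|\le1+\beta$. Passing to $H_0$ changes the partial sums by at most $\beta$. As $\widehat{H_0}(0)\ge3/5$, the function $H=H_0/\widehat{H_0}(0)$ is as required.
\end{proof}

Let $f\in A(\TT)$ be real, $\Lambda$ an ordered set, and $Z\subset\{f=0\}$. Put $X=f_\Lambda$ and $Y=f-X$. We call $(f,\Lambda,Z)$ \emph{$\eps$-good} if
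\begin{enumerate}
\item[(G1)] $\|\widehat Y\|_\infty\le\eps$;
\item[(G2)] $|X|\le\eps$ on $Z\cup\{f\ne0\}$;
\item[(G3)] $|S_nY|\le\eps$ on $Z$, for all $n$.
\end{enumerate}

\begin{lem}\label{step}
Let $(f,\Lambda,Z)$ be $\eps$-good, $0<\eps'\le\eps$ and $N\in\ZZ^+$. There is an $\eps'$-good triple $(f',\Lambda',Z')$, with $Z'=\{f=0\}$, such that
\begin{enumerate}
\item[(a)] $\|\widehat{f'}-\widehat f\|_\infty\le\eps'$;
\item[(b)] $\Lambda'\supset[-N,N]$, and $\Lambda$, with its order, is an initial segment of $\Lambda'$;
\item[(c)] $|f'_\Theta|\le C\eps$ on $Z\cup\{f'\ne0\}$, for every initial segment $\Theta\supset\Lambda$ of $\Lambda'$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\kappa=\eps'/5$. Take $H,\Gamma,P$ from Lemma \ref{H}, with $\delta\|f\|_A\le\kappa$. Choose $D\ge N$ so that $\Lambda\subset[-D,D]$ and $\tilde f=S_Df$ satisfies $\|f-\tilde f\|_A\|H\|_A\le\kappa$. Put
\[
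r=2D+1,\qquad f'=fH_{[r]},\qquad G=\tilde fH_{[r]},\qquad\Lambda'=[-D,D]+r\Gamma.
\]
Then $f'=0$ on $Z'$, and (a) follows from Lemma \ref{H}(a). Also $\|f'-G\|_A\le\kappa$. So in any sum over a set of frequencies we may replace $f'$ by $G$, with an error of at most $\kappa$. For $|l|\le D$ we have $\widehat G(l+rk)=\widehat f(l)\widehat H(k)$. Therefore
\[
G_{\Lambda'}=\tilde fP_{[r]},\qquad G-G_{\Lambda'}=\tilde f\,(H-P)_{[r]}.
\]

\emph{The new triple is good.} The coefficients of $G-G_{\Lambda'}$ are at most $\delta\|f\|_A\le\kappa$, which gives (G1). On $Z'$ we have $|\tilde f|\,\|H\|_A\le\kappa$. Where $f'\ne0$ we have $|P_{[r]}|\le\delta$. In both cases $|G_{\Lambda'}|\le\kappa$, which gives (G2).

A symmetric partial sum of $G-G_{\Lambda'}$ consists of $\tilde f$ times a partial sum of $(H-P)_{[r]}$, and at most two incomplete blocks. Each of these blocks is bounded by $\delta\|f\|_A$. On $Z'$ the total is at most $3\kappa$, which gives (G3).

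\emph{The order.} We follow the identity
\[
G_{\Lambda'}=X+(S_DY)P_{[r]}+X(P_{[r]}-1).
\]
Its three terms correspond to the partition of $\Lambda'$ into
\[
\Lambda,\qquad([-D,D]\setminus\Lambda)+r\Gamma,\qquad\Lambda+r(\Gamma\setminus\{0\}).
\]
We list these parts one after another, keeping the order of $\Lambda$. On $Z\cup\{f'\ne0\}$ we have
\begin{equation}\label{key}
|X|\le\eps,\qquad|(S_nY)P_{[r]}|\le C\eps\quad\text{for all }n.
\end{equation}
The first bound is (G2), since $f'\ne0$ implies $f\ne0$. On $Z$ the second follows from (G3) and $|P|\le C_1$. Where $f'\ne0$ it follows from $|S_nY|\le\|f\|_A$ and $|P_{[r]}|\le\delta$.

Let $\Gamma$ be listed as $0,\pm k_1,\pm k_2,\dots$. In the second part the \emph{low} frequency leads. Take the positive $l\in[-D,D]\setminus\Lambda$ in increasing order. For each of them list the pairs $\pm(l+rk)$ with $k=0,k_1,-k_1,k_2,-k_2,\dots$. A partial sum of $G$ ending in this part is
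\[
X+(S_{l-1}Y)P_{[r]}+2\operatorname{Re}\bigl(\widehat Y(l)e_lV_{[r]}\bigr),
\]
where $V$ is a partial sum of $P$ with at most one additional term. Thus $|V|\le C_1+1$. By (\ref{key}) and (G1), the sum is bounded by $C\eps$ on $Z\cup\{f'\ne0\}$.

In the third part the \emph{high} frequency leads. For $i=1,2,\dots$ in turn, list the pairs $\pm(l+rk_i)$, $l\in\Lambda$, in any order. A partial sum of $G$ ending in this part is
\[
(S_DY)P_{[r]}+XV_{[r]},
\]
with $V$ a partial sum of $P$, plus an incomplete block bounded by $2\delta\|f\|_A$. By (\ref{key}) and $|V|\le C_1$, it too is bounded by $C\eps$ on $Z\cup\{f'\ne0\}$. This proves (b) and (c).
\end{proof}

\begin{proof}[Proof of Theorem \ref{SU}]
The triple $(f_0,\Lambda_0,Z_0)=(1,\{0\},\emptyset)$ is $\eps_0$-good with $\eps_0=1$. Given the $\eps_n$-good triple $(f_n,\Lambda_n,Z_n)$, obtain the next one from Lemma \ref{step} with
\[
N=n+1,\qquad\eps'=\eps_{n+1}=4^{-n-1}/|\Lambda_n|.
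\]
The ordered sets $\Lambda_n$ extend one another and exhaust $\ZZ$. They define a listing $0,\pm\tau(1),\pm\tau(2),\dots$, where $\tau$ is a permutation of $\ZZ^+$.

The limits $c_k=\lim\widehat{f_n}(k)$ exist uniformly in $k$. Hence $c_k\to0$, $c_{-k}=\overline{c_k}$ and $|c_0-1|\le1/3$. Moreover
\[
\sum_{k\in\Lambda_{n+1}}|c_k-\widehat{f_{n+1}}(k)|\le|\Lambda_{n+1}|\sum_{i\ge n+2}\eps_i\le4^{-n}.
\]
So every initial segment $\Theta$ with $\Lambda_n\subset\Theta\subset\Lambda_{n+1}$, $n\ge1$, satisfies
\begin{equation}\label{last}
\Bigl|\sum_{k\in\Theta}c_ke^{ikt}\Bigr|\le C4^{-n}\qquad\text{if }f_{n-1}(t)=0\text{ or }f_{n+1}(t)\ne0.
\end{equation}

The zero sets of the $f_n$ increase. Thus, for a given $t$, either $f_n(t)\ne0$ for all $n$, or $f_n(t)=0$ for all large $n$. In both cases (\ref{last}) applies for all large $n$. The rearranged series therefore converges to zero at every point. Dividing by $-c_0$ and moving the constant term to the other side proves the theorem.
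\end{proof}

\end{document}
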